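# Periodic orbits fill the action and linking spectra of a disk diffeomorphism

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $f$ be a chain recurrent, orientation-preserving $C^1$ diffeomorphism of the closed disk, for example an area-preserving one. For every invariant measure $\nu$, we prove that the linking numbers of periodic orbits with $\nu$ are dense in the interval formed by the linking numbers of all invariant probability measures with $\nu$. For pseudo-rotations this gives the Calabi identity of Hutchings and Le Calvez in class $C^1$ with no boundary condition. For general area-preserving maps it shows that the closure of the mean action spectrum is an interval containing every asymptotic mean action. This answers, for the disk, a question of Hutchings and a question of Bechara Senior, Hryniewicz and Salomão.

## 1. Introduction

Let $f$ be an orientation-preserving $C^1$ diffeomorphism of the closed unit disk $\mathbb D$. Fix a continuous path $(f_t)_{0\le t\le1}$ in $\mathrm{Diff}^1(\mathbb D)$ from the identity to $f$, and extend it by $f_{t+1}=f_t\circ f$. Let $\theta\in\mathbb R$ be its rotation number on $\partial\mathbb D$.

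Write $\mathcal M$ for the set of invariant Borel probability measures, with the weak\* topology, and $\mathcal P$ for the set of periodic orbits. The uniform probability on a finite orbit $O$ is $\delta_O$, and $\langle a\rangle_O=\int a\,d\delta_O$. Fix $\beta\in\mathcal M$ supported on $\partial\mathbb D$.

The *winding* of a path in $\mathbb R^2\setminus\{0\}$ is the variation of its argument divided by $2\pi$. For $z\ne z'$, let $w_n(z,z')$ be the winding of $f_t(z)-f_t(z')$ over $0\le t\le n$. Let $w_n(z,z)$ be the winding of $Df_t(z)e_1$. The *linking form* (compare [GG, Gh]) is
$$Q(\mu,\nu)=\lim_{n\to\infty}\frac1n\iint w_n\,d\mu\,d\nu .$$
It is a symmetric bilinear form on finite signed invariant measures. For distinct periodic orbits, $Q(\delta_O,\delta_{O'})$ is the linking number of their closed braids divided by $|O||O'|$.

Suppose that $f$ preserves $\omega=\frac1\pi dx\wedge dy$, and put $\lambda=\frac1{2\pi}(x\,dy-y\,dx)$. The *action* $A:\mathbb D\to\mathbb R$ and the *Calabi invariant* are defined by
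$$dA=f^*\lambda-\lambda,\qquad \int A\,d\beta=\theta,\qquad \mathrm{CAL}=\int_{\mathbb D}A\,\omega .$$
In the notation of [LC2], $\widetilde{\mathrm{Cal}}=\pi^2\,\mathrm{CAL}$. The *mean action spectrum* is $\{\langle A\rangle_O:O\in\mathcal P\}$. An area-preserving $f$ with exactly one periodic point is a *pseudo-rotation*.

### Previous results

Hutchings [H] proved that $\mathrm{CAL}<\theta$ implies $\inf_O\langle A\rangle_O\le \mathrm{CAL}$, for $C^\infty$ maps that are rotations near the boundary. Pirnapasov [Pi] removed the boundary condition and deduced $\mathrm{CAL}=\theta$ for $C^\infty$ pseudo-rotations.

Le Calvez [LC2] proved $\mathrm{CAL}=\theta$ for $C^1$ pseudo-rotations whose boundary map is $C^1$-conjugate to a rotation. Under the same hypotheses, Bechara Senior, Le Calvez and Pirnapasov [BLP] proved that all asymptotic mean actions and asymptotic orbit linking numbers equal $\theta$.

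For general area-preserving disk maps there are two questions.

1. Do the asymptotic mean actions of all points have the same closure as the mean action spectrum? This question comes from [BHS] and is stated in this form in [BLP, §1.1]. The answer is known to be yes for autonomous maps and for the pseudo-rotations of [BLP].
2. Is the closure of the mean action spectrum an interval? This is the disk case of a question of Hutchings [ACPS, Question 1.1]. The answer is known to be yes for autonomous maps. Alizadeh, Cristofaro-Gardiner, Pirnapasov and Shelukhin [ACPS] proved that, for a smooth map that is neither periodic nor a pseudo-rotation, the closure *contains* an interval of positive length.

### New results

An *$\varepsilon$-chain* is a finite sequence with $|f(z_i)-z_{i+1}|\le\varepsilon$. The map $f$ is *chain recurrent* if every point lies on a closed $\varepsilon$-chain for every $\varepsilon>0$. Area-preserving maps are chain recurrent, by Poincaré recurrence.

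**Theorem A.** *Let $f$ be a chain recurrent, orientation-preserving $C^1$ diffeomorphism of $\mathbb D$.*

1. *For every finite signed invariant measure $\nu$,*
$$\overline{\{Q(\delta_O,\nu):O\in\mathcal P\}}=\{Q(\mu,\nu):\mu\in\mathcal M\},$$
*and this set is a compact interval.*
2. *For every $\mu\in\mathcal M$ there is $\sigma$ in the closed convex hull of $\{\delta_O:O\in\mathcal P\}$ such that $Q(\sigma,\cdot)=Q(\mu,\cdot)$.*

**Corollary B.** *If in addition $f$ has exactly one periodic point, then $Q\equiv\theta$ on $\mathcal M\times\mathcal M$, and*
$$\frac1{N^2}\sum_{0\le i,j<N}w_1(f^iz,f^jz')\longrightarrow\theta$$
*uniformly over pairs $z,z'$ on distinct orbits. For every $C^1$ pseudo-rotation, $\mathrm{CAL}=\theta$ and $\frac1N\sum_{i<N}A\circ f^i\to\theta$ uniformly.*

This removes the boundary hypothesis from the main theorems of [LC2] and [BLP]. The linking statements do not need area preservation.

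**Corollary C.** *For every $C^1$ diffeomorphism of $\mathbb D$ preserving $\omega$, the closure of the mean action spectrum is the compact interval $\{\int A\,d\mu:\mu\in\mathcal M\}$. It contains $\mathrm{CAL}$, $\theta$, and every limit point of $\frac1N\sum_{i<N}A(f^iz)$ for every $z\in\mathbb D$. Thus both questions have a positive answer.*

**Corollary D.** *Under the hypotheses of Theorem A, the numbers $Q(\delta_O,\delta_{O'})$, for $O,O'\in\mathcal P$, are dense in $Q(\mathcal M\times\mathcal M)$. In particular, Ghys's right-handedness condition, $Q>0$ on $\mathcal M\times\mathcal M$, holds if and only if $\inf_{O,O'}Q(\delta_O,\delta_{O'})>0$.*

Chain recurrence cannot be dropped. Take a smooth map $re^{2\pi i\vartheta}\mapsto \varrho(r)e^{2\pi i(\vartheta+h(r))}$, where $\varrho$ fixes only $0,\frac12,1$, and where $h(0)=h(1)$ and $h(\frac12)$ are distinct irrationals. Its only periodic point is $0$, but $Q(\cdot,\delta_0)$ takes both values $h(0)$ and $h(\frac12)$.

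### Method

We differentiate the Weyl law for periodic Floer homology (PFH) with respect to the *invariant measure*, keeping the map almost fixed. This requires a Weyl law that is uniform in the measure. We obtain it in §3 from the fact that the relevant generating functions form a totally bounded set. In §4 we use it to compare arbitrary invariant measures with periodic ones. That reduces Theorem A to finitely supported $\nu$, which we treat in §5 by Nielsen–Thurston theory.

Differentiating a Weyl law in a parameter is an idea of Marques–Neves–Song [MNS], used in dynamics by Irie [I] and Prasad [Pr]. Decomposing into untwisted maps and computing winding by counting signs follow Le Calvez [LC2]. The coordinates of §3 are the Knothe–Rosenblatt maps and Sklar's copulas. The Poincaré–Birkhoff theorem is applied in annular covers as in [GLP].

## 2. The linking form

We repeatedly use the fact that, along a path in $GL_2^+(\mathbb R)$, the windings of the images of any two nonzero vectors differ by at most $\frac12$.

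**Lemma 1.**

(a) *The limit defining $Q$ exists. There are continuous functions $W_n$ on $\mathbb D^2$ with $|w_n-W_n|\le1$ and*
$$\Big|nQ(\mu,\nu)-\iint W_n\,d\mu\,d\nu\Big|\le\tfrac32\qquad(\mu,\nu\in\mathcal M).$$
*In particular, $Q$ is jointly continuous on $\mathcal M\times\mathcal M$.*

(b) *If $\beta'\in\mathcal M$ is supported on $\partial\mathbb D$, then $Q(\beta',\cdot)\equiv\theta$ on $\mathcal M$.*

(c) *If $f$ preserves $\omega$, then $Q(\mu,\omega)=\int A\,d\mu$ for all $\mu\in\mathcal M$ (compare [B]).*

*Proof.* (a) The function $w_n$ is continuous off the diagonal. We have $f_t(z)-f_t(z')=M_t(z-z')$, where $M_t$ is the average of $Df_t$ on $[z,z']$. Hence $|w_n-w_n(p,p)|\le1$ near each diagonal point $(p,p)$. A partition of unity gives $W_n$.

The function $w_{n+k}-w_n-w_k\circ(f^n\times f^n)$ vanishes off the diagonal and is bounded by $\frac12$ on it. So $q_n=\iint w_n\,d\mu\,d\nu$ satisfies $|q_{n+k}-q_n-q_k|\le\frac12$. Therefore $q_n/n$ converges and $|q_n-nQ(\mu,\nu)|\le\frac12$.

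(b) If $z\in\partial\mathbb D$ and $z'\ne z$, then $f_t(z)-f_t(z')$ makes an acute angle with $f_t(z)$. Thus $|w_n(z,z')-n\theta|\le\frac32$. By continuity, $|W_n-n\theta|\le\frac52$ on $\partial\mathbb D\times\mathbb D$. Apply (a).

(c) Put $\alpha_{z'}=\frac1{2\pi}d\arg(z-z')$. The identity $\int_{\mathbb D}(z-z')^{-1}\omega(z')=\bar z$ gives $\int\alpha_{z'}\,\omega(z')=\lambda$ on $\mathbb D$. For a segment $\ell=[z_0,z_1]$ and $z'\notin\ell$,
$$w_1(z_1,z')-w_1(z_0,z')=\int_{f(\ell)}\alpha_{f(z')}-\int_\ell\alpha_{z'} .$$
Integrating in $z'$ shows that $z\mapsto\int w_1(z,z')\,\omega(z')$ is a primitive of $f^*\lambda-\lambda$. The diagonal is $(\mu\times\omega)$-null, so the integral of this primitive against $\mu$ is $Q(\mu,\omega)$. By (b), the primitive is $A$. ∎

From now on $f$ is chain recurrent. Since $\mathbb D$ is compact and connected, every positive power of $f$ is then *chain transitive*: any point can be joined to any other by an $\varepsilon$-chain, for every $\varepsilon>0$.

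## 3. A Weyl law uniform in the measure

Let $\Sigma=[-3,3]^2$. A *horizontal shear* is a smooth diffeomorphism $(x,y)\mapsto(\xi(x,y),y)$ of $\Sigma$ with $\partial_x\xi>0$. Vertical shears are defined symmetrically.

A *cycle of length $2m$* is a sequence $\rho_0,\dots,\rho_{2m}=\rho_0$ of smooth, strictly positive probability densities on $\Sigma$ such that $\rho_j$ and $\rho_{j+1}$ have the same $y$-marginal for even $j$, and the same $x$-marginal for odd $j$. Put
$$R_j(x,y)=\int_{[-3,x]\times[-3,y]}\rho_j .$$
For even $j$, a unique horizontal shear $S_j$ carries $\rho_j$ to $\rho_{j+1}$. It is given by
$$(\partial_yR_{j+1})(\xi(x,y),y)=(\partial_yR_j)(x,y).\tag{1}$$
For odd $j$ there is likewise a unique vertical shear $S_j$. The map $G=S_{2m-1}\circ\dots\circ S_0$ preserves $\rho_0$. For $z\in\Sigma$, write $z_0=z$, $z_{j+1}=S_j(z_j)$ and $z_j=(x_j,y_j)$.

Now let the cycle depend smoothly on $s\in[0,1]$, and let a dot denote $\partial_s$. Define
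$$\Lambda_s(z)=\sum_{j=1}^{2m}(-1)^j\dot R_j(z_j).$$

**Proposition 2.** *For every $m$ and $\delta>0$ there is $d=d(m,\delta)$ with the following property. For every smooth family of cycles of length $2m$, there are $s_0$ and a periodic orbit $O$ of $G_{s_0}$, of period at most $d$, such that*
$$\langle\Lambda_{s_0}\rangle_O\ \ge\ \int_0^1\!\!\int_\Sigma\Lambda_s\,\rho_0^s\,ds-\delta .$$

### 3.1. Spectral invariants

Give $S^2$ a constant multiple $\varpi$ of the round area form, and use the convention $\varpi(X_H,\cdot)=dH$. The action of a $k$-periodic orbit $\gamma$ with capping disk $v$ is $\int_0^kH(t,\gamma(t))\,dt+\int v^*\varpi$.

The PFH spectral invariants are functions $c_d:C^\infty(\mathbb R/\mathbb Z\times S^2)\to\mathbb R$, for $d\ge1$, with the following properties.

- **(P1)** $|c_d(H)-c_d(H')|\le d\,\|H-H'\|_\infty$.
- **(P2)** $c_d(H)$ is a sum of actions of capped periodic orbits whose integer periods add up to $d$.
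- **(P3)** $(c_d(H)-c_d(0))/d$ tends to the mean value of $H$ on $\mathbb R/\mathbb Z\times S^2$.

See [CHS, §§2.2 and 3] for (P1) and (P2). The Weyl law (P3) is proved in [CPZ] and [EH]. By (P1), $c_d$ extends to continuous $H$, and (P1) and (P3) remain true for the extension.

**Lemma 3.** *Let $(H_s)_{0\le s\le1}$ be a smooth family of Hamiltonians. Suppose that*
$$\int_0^k\dot H_s(t,\gamma(t))\,dt\le kb$$
*for all $s$, all $k\le d$ and all $k$-periodic orbits $\gamma$ of $H_s$. Then $c_d(H_1)-c_d(H_0)\le db$.*

*Proof.* By compactness, the hypothesis holds with $b+\varepsilon$ for every sufficiently $C^2$-close family. By (P1) we may therefore assume that $H$ is real-analytic in $(s,t,z)$.

Let $\varphi_s^t$ be the flow. For $k\le d$, the set $\{(s,z)\in(0,1)\times S^2:\varphi_s^k(z)=z\}$ is analytic, hence a countable union of submanifolds. Locally on each submanifold, cappings can be chosen smoothly. Periodic orbits are critical points of the action $\mathcal A$, so on the submanifold
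$$d\mathcal A=\Big(\int_0^k\dot H_s\,dt\Big)ds .$$
Near a regular point of the coordinate $s$, the action is thus a smooth function of $s$ alone, with derivative at most $kb$. By Sard's theorem, almost every $s$ is a regular value on all these submanifolds.

There are countably many classes of cappings. By (P2), there is therefore a countable family of smooth functions on open intervals, all with derivative at most $db$, such that for almost every $s$ one of them takes the value $c_d(H_s)$ at $s$. The function $s\mapsto c_d(H_s)$ is Lipschitz. Two locally Lipschitz functions have equal derivatives almost everywhere on the set where they agree. So its derivative is at most $db$ almost everywhere. ∎

### 3.2. Generating functions

Let $\square=[0,1]^2$. Let $\mathcal C$ be the set of smooth functions $C$ on $\square$ with $C_{XY}>0$ and $C(X,Y)=XY$ on $\partial\square$. This set is convex. Its members satisfy $0\le C_X,C_Y\le1$, so $\mathcal C$ is totally bounded in the supremum norm.

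For $C\in\mathcal C$, the maps $(X,Y)\mapsto(C_Y,Y)$ and $(X,Y)\mapsto(X,C_X)$ are diffeomorphisms of $\square$. They preserve each side and have the same Jacobian. Hence
$$T_C(C_Y,Y)=(X,C_X)$$
defines an area-preserving diffeomorphism of $\square$. It is the identity when $C=XY$. For $\mathbf C=(C_1,\dots,C_{2m})$, set
$$T_{\mathbf C}=T_{C_{2m}}^{-1}T_{C_{2m-1}}\cdots T_{C_2}^{-1}T_{C_1}.$$

For a smooth path $T_s=(T^1,T^2)$ of such maps, its *generator* is the function $k_s$ that vanishes on $\partial\square$ and satisfies $dk_s=\dot T^1dT^2-\dot T^2dT^1$. The Hamiltonian of the path is $k_s\circ T_s^{-1}$. The generator of $T'_sT_s$ is $k'_s\circ T_s+k_s$.

For a path $C_s$, write $T_{C_s}(p,Y)=(X,q)$. Differentiating $d[C_s(X,Y)]=q\,dX+p\,dY$ in $s$, at fixed $(p,Y)$, gives
$$\dot X\,dq-\dot q\,dX=-d[\dot C(X,Y)].$$
So the generator of $T_{\mathbf C_s}$ is
$$k_s=\sum_{j=1}^{2m}(-1)^j\dot C_j(X_j,Y_j),\tag{2}$$
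where $(X_j,Y_j)$ is the argument of $C_j$ when the $j$-th factor is applied.

Join $(XY,\dots,XY)$ to $\mathbf C$ by a straight segment, with a fixed smooth time parametrization that is constant near its ends. Let $H_{\mathbf C}$ be the Hamiltonian of the resulting isotopy. It vanishes on $\partial\square$. Put $I(\mathbf C)=\int_0^1\int_\square H_{\mathbf C}$.

For a path $\mathbf C_s$, let $\varphi_s^t$ be the flow of $H_s=H_{\mathbf C_s}$. Then
$$k_s(z)=\int_0^1\dot H_s(t,\varphi_s^t(z))\,dt,\qquad \frac d{ds}I(\mathbf C_s)=\int_\square k_s .\tag{3}$$
Indeed, the $t$-derivative of the one-form $\det(\partial_s\varphi_s^t,D\varphi_s^t\,\cdot)$ is $d(\dot H_s\circ\varphi_s^t)$. So the two sides of the first identity have the same differential, and both vanish on $\partial\square$. The second identity follows by integration.

**Lemma 4.** *For every $m$ and $\delta>0$ there is $d$ such that, for every smooth path $\mathbf C_s$ in $\mathcal C^{2m}$,*
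$$b:=\max\{\langle k_s\rangle_O: s\in[0,1],\ O\text{ a periodic orbit of }T_{\mathbf C_s},\ |O|\le d\}\ \ge\ \int_0^1\!\!\int_\square k_s\,ds-\delta .$$

*Proof.* The maximum exists by compactness. Also $b\ge0$, because the corners are fixed.

Embed a neighborhood of $\square$ symplectically in a sphere of area $1+\eta$, where $0<2m\eta\le\delta/4$. Extend $H_{\mathbf C}$ continuously by zero, and put $e_d(\mathbf C)=(c_d(H_{\mathbf C})-c_d(0))/d$. We claim that for every $d$ and every path,
$$e_d(\mathbf C_1)-e_d(\mathbf C_0)\le b.\tag{4}$$
Extend $H_s$ to the sphere smoothly in $(s,t,z)$, and multiply it by a cutoff equal to $1$ on $\square$. Both $H_s$ and $\dot H_s$ vanish on $\partial\square$, so we can make both smaller than $\varepsilon$ in absolute value outside $\square$. The flow on $\square$ is unchanged, and $\square$ is invariant. By (3), Lemma 3 applies with $b+\varepsilon$. Letting $\varepsilon\to0$ and using (P1) proves (4).

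Apply (2), (3) and (4) to straight segments, in both directions. This shows that $I$ and all the $e_d$ are $1$-Lipschitz for the distance $\sum_j\|C_j-C_j'\|_\infty$. In particular $|I|\le2m$.

By (P3), $e_d\to I/(1+\eta)$ pointwise. Since $\mathcal C^{2m}$ is totally bounded, the convergence is uniform. Choose $d$ with $|e_d-I|\le\delta/2$ on $\mathcal C^{2m}$, and conclude by (3) and (4). ∎

### 3.3. Proof of Proposition 2

Put $U_j(x)=R_j(x,3)$ and $V_j(y)=R_j(3,y)$. Define $C_j\in\mathcal C$ by
$$R_j(x,y)=C_j(U_j(x),V_j(y)).\tag{5}$$
With the derivatives of $C_j$ evaluated at $(U_j(x),V_j(y))$, set
$$\Phi_j=(\partial_YC_j,\,V_j),\qquad \Psi_j=(U_j,\,\partial_XC_j).$$
These are diffeomorphisms $\Sigma\to\square$ carrying $\rho_j$ to Lebesgue measure, and $T_{C_j}=\Psi_j\Phi_j^{-1}$.

By (1), $\Phi_{j+1}S_j=\Phi_j$ for even $j$. Likewise $\Psi_{j+1}S_j=\Psi_j$ for odd $j$. Hence $\Phi_0G\Phi_0^{-1}=T_{\mathbf C}$. At the point $\Phi_0(z)$, the arguments in (2) are $(X_j,Y_j)=(U_j(x_j),V_j(y_j))$.

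Differentiating (5) gives
$$\dot C_j=\dot R_j-\partial_XC_j\,\dot U_j-\partial_YC_j\,\dot V_j .$$
Insert this in (2). For odd $j$, the $\dot U$-terms with indices $j$ and $j+1$ cancel, because $U_j=U_{j+1}$ and $\Psi_j(z_j)=\Psi_{j+1}(z_{j+1})$. The $\dot V$-terms cancel in the same way for even $j$, leaving those with indices $1$ and $2m$. With $v_s=\partial_YC_0\,\dot V_0$, viewed as a function on $\Sigma$, we obtain
$$k_s\circ\Phi_0=\Lambda_s+v_s-v_s\circ G_s .$$
Thus $k_s\circ\Phi_0$ and $\Lambda_s$ have the same integral against every $G_s$-invariant measure. Proposition 2 now follows from Lemma 4. ∎

## 4. An inequality for all invariant measures

**Proposition 5.** *For every $\mu\in\mathcal M$ and every finite signed invariant measure $\nu$,*
$$Q(\mu,\nu)\le\max\Big\{Q(\beta,\nu),\ \sup_{O\in\mathcal P}Q(\delta_O,\nu)\Big\}.$$

We prove the corresponding inequality for $f^n$ up to an absolute constant, and then divide by $n$. Fix $n$ and put $k=\lfloor n\theta\rfloor$.

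If $g$ is isotopic to the identity of $\Sigma$ relative to $\partial\Sigma$, let $w_g(z,z')$, for $z\ne z'$, be the winding along such an isotopy. It does not depend on the isotopy. Indeed, the difference between two choices is a continuous integer-valued function on the connected space of distinct pairs, and it vanishes on pairs in $\partial\Sigma$.

**Lemma 6.** *There are a homeomorphism $F$ of $\Sigma$, an integer $m$ and a continuous function $W$ on $\Sigma^2$ such that:*

(i) *$F=f^n$ on $\mathbb D$, and $F$ is chain transitive;*

(ii) *$|W-(W_n-k)|\le2$ on $\mathbb D^2$, and $|W|\le\frac72$ on $(\Sigma\setminus\mathbb D)\times\mathbb D$;*

(iii) *$F$ is a uniform limit of maps $g=E_{2m-3}\circ\dots\circ E_0$ with $|w_g-W|\le1$ off the diagonal. Here $E_j$ is a shear equal to the identity near $\partial\Sigma$, horizontal for even $j$ and vertical for odd $j$.*

*Proof.* On $\mathbb D$, let $F_t=e^{-2\pi ikt}f_{nt}$ for $0\le t\le1$. Let $h_t:\mathbb R\to\mathbb R$ lift its boundary isotopy, with $h_0=\mathrm{id}$. The translation number of $h_1$ lies in $[0,1)$, so $|h_1-\mathrm{id}|\le2$.

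Choose a smooth $\zeta:[1,\infty)\to[0,1]$ with $\zeta(1)=1$ and $\zeta=0$ on $[2,\infty)$. For $r\ge1$, put
$$F_t(re^{2\pi i\vartheta})=r\exp\big(2\pi i[\vartheta+\zeta(r)(h_t(\vartheta)-\vartheta)]\big),$$
and let $F=F_1$. Outside $\mathbb D$ the map $F$ preserves $|z|$. Small radial jumps therefore give chains from any point to $\mathbb D$, and from $\mathbb D$ to any point. This proves (i).

For $p\in\Sigma$, define a set $\mathcal D(p)$ of paths of matrices. If $|p|\ne1$, it consists of $t\mapsto DF_t(p)$. If $|p|=1$, it consists of the convex combinations, with constant coefficients, of the inner and outer derivative paths.

The inner and outer derivatives agree on the tangent to the unit circle. So the determinant is affine along their convex combinations, and hence positive. Thus $\mathcal D=\bigcup_p\mathcal D(p)$ is a compact set of paths in $GL_2^+(\mathbb R)$. Moreover, all paths in $\mathcal D(p)$ agree on some nonzero vector. Call its winding $c(p)$.

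Let $g_t$ be the convolution of $F_t$ with an even, nonnegative mollifier of small radius. Then $g_0=\mathrm{id}$, and $g_t=\mathrm{id}$ on $|z|\ge\frac52$. Any average of the paths $t\mapsto DF_t(z)$, over points $z$ close to $p$, is uniformly close to a member of $\mathcal D(p)$. This has two consequences when the radius is small.

First, all the paths $t\mapsto Dg_t(z)$ are uniformly close to $\mathcal D$. So $g_t$ is a proper local diffeomorphism of the plane, hence a diffeomorphism. Also, there is an integer $l$, independent of the radius, such that each map $K=g_{(i+1)/l}\circ g_{i/l}^{-1}$ satisfies $\|DK-\mathrm{Id}\|\le\frac12$. Such a map is the horizontal shear $(K^1(x,y),y)$ followed by a vertical shear. Take $m=l+1$ and $g=g_1$.

Second, for distinct $z,z'$ near $p$ we have $g_t(z)-g_t(z')=M_t(z-z')$, where $M_t$ is an average of the kind above. Hence $|w_g-c(p)|\le1$ on a neighborhood of $(p,p)$ that is independent of the radius. Away from the diagonal, $w_g\to w_F$ locally uniformly. A partition of unity now gives one continuous $W$ satisfying (iii) for all small radii. In the limit, $|w_F-W|\le1$.

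On $\mathbb D^2$ we have $w_F=w_n-k$ off the diagonal, which gives the first part of (ii). If $|z|>1\ge|z'|$, then $F_t(z)-F_t(z')$ makes an acute angle with $F_t(z)$. So $|w_F(z,z')|\le2+\frac12$, which gives the second part. ∎

*Proof of Proposition 5.* By Lemma 1(b), subtracting a multiple of $\beta$ from $\nu$ changes both sides equally. After scaling, we may therefore assume that $\nu=\nu_1-\nu_0$ with $\nu_0,\nu_1\in\mathcal M$. Then $Q(\beta,\nu)=0$.

The function $a(z)=\int W(z,z')\,d\nu(z')$ is continuous on $\Sigma$. By Lemmas 1(a) and 6(ii),
$$\Big|\int a\,d\mu'-nQ(\mu',\nu)\Big|\le7\quad(\mu'\in\mathcal M),\qquad |a|\le7\ \text{ outside }\mathbb D.\tag{6}$$
Fix $\tau\in(0,\frac12)$ with $\tau\|a\|_\infty\le1$, and let $d=d(m,\tau)$ be given by Proposition 2. Let $\varepsilon>0$ be small, and choose $g$ as in Lemma 6 with $|g-F|\le\varepsilon$. The numbers $m$, $\tau$ and $d$ do not depend on $\varepsilon$.

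**Step 1: random paths.** Choose a smooth kernel $\kappa(x,x')\ge0$ on $[-3,3]^2$, positive exactly when $|x-x'|<\varepsilon$, with $\int\kappa(x,x')\,dx'=1$. For $p\in\Sigma$, put $\kappa_p(x,y)=\kappa(p_1,x)\kappa(p_2,y)$.

Call a probability $\pi$ on $\Sigma^2$ *admissible* if its two marginals agree and it is supported in $\{(p,q):|F(p)-q|\le\varepsilon\}$. Draw $(p,q)$ with law $\pi$. Then draw $z_0'$ and $z'_{2m}$ independently, with densities $\kappa_p$ and $\kappa_q$. Writing $z_j'=(x_j',y_j')$, define
$$z'_{j+1}=E_j(z'_j)\quad(0\le j\le2m-3),\qquad z'_{2m-1}=(x'_{2m},\,y'_{2m-2}).$$

The law of $z_j'$ has a smooth density $\rho_j^\pi$, depending affinely on $\pi$. For $j=2m-1$, smoothness holds because the two coordinates are independent given $(p,q)$. The steps of the path are alternately horizontal and vertical, and $\rho_0^\pi=\rho_{2m}^\pi$. So these densities form a cycle whenever they are positive.

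**Step 2: positivity.** Take a dense sequence $(p_i)_{i\ge1}$ in $\Sigma$. By Lemma 6(i), the pair $p_i,g(p_i)$ extends to a closed $\varepsilon$-chain of $F$. The uniform measure on the consecutive pairs of this chain is admissible. Sum these measures with weights $2^{-i}$. The result is an admissible $\pi_*$ whose support contains the graph of $g$.

Fix $z\in\Sigma$. The conditional density of $z_j'$ at $z$ is continuous in $(p,q)$ and is positive at some point $(p,g(p))$. For $j\le2m-2$, take $p=(E_{j-1}\circ\dots\circ E_0)^{-1}(z)$. For $j\ge2m-1$, take $p=g^{-1}(z)$. Hence every $\rho_j^{\pi_*}$ is strictly positive.

For $\mu'\in\mathcal M$, the measure $\pi_{\mu'}=(\mathrm{id},F)_*\mu'$ is admissible. Therefore
$$\pi_s=(1-2\tau)\pi_\mu+\tau\pi_*+\tau\big((1-s)\pi_{\nu_0}+s\pi_{\nu_1}\big)$$
defines a smooth family of cycles. We use the notation of §3 for this family.

**Step 3: $G_s$ is close to $F$.** By uniqueness of the shears, $S_j=E_j$ for $j\le2m-3$. By uniform continuity of $F$, almost surely
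$$|z'_{2m-2}-z'_{2m}|=|g(z'_0)-z'_{2m}|\le\varepsilon',$$
where $\varepsilon'$ is independent of $s$ and tends to $0$ with $\varepsilon$.

Let $j=2m-2$. For every interval $J$,
$$\mathbb P(x_j'\le x,\ y_j'\in J)\le\mathbb P(x'_{j+1}\le x+\varepsilon',\ y'_{j+1}\in J).$$
Hence $\partial_yR_j(x,y)\le\partial_yR_{j+1}(x+\varepsilon',y)$ whenever $x+\varepsilon'\le3$. By (1), $\xi(x,y)\le x+\varepsilon'$ everywhere. Symmetrically, $\xi(x,y)\ge x-\varepsilon'$. The same argument applies to $S_{2m-1}$. So
$$|G_s-F|\le\varepsilon+2\varepsilon'.\tag{7}$$

**Step 4: $\Lambda_s$ measures winding.** Fix $s$ and $z$, and put
$$\mathcal N=\sum_{j=1}^{2m}(-1)^j\,\mathbf 1\{x_j'\le x_j,\ y_j'\le y_j\}.$$
Since $\dot\pi_s=\tau(\pi_{\nu_1}-\pi_{\nu_0})$, we have
$$\Lambda_s(z)=\tau(\mathbb E_1\mathcal N-\mathbb E_0\mathcal N),$$
where $\mathbb E_i$ is expectation for the random path built from $\pi_{\nu_i}$.

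Almost surely none of the points $z_j-z_j'$ lies on a coordinate axis. The polygonal path through these points has horizontal and vertical edges, so it avoids the origin. Group the terms of $\mathcal N$ in pairs $(j,j+1)$ with $j$ odd. This shows that $\mathcal N$ is the algebraic number of crossings of the positive horizontal axis. So $\mathcal N$ differs from the winding of the path by at most $1$.

The first $2m-2$ edges are traced by the concatenation of the linear isotopies from the identity to the $E_j$. Their total winding is $w_g(z,z_0')$. Each of the last two edges has winding at most $\frac12$ in absolute value. Therefore $|\mathcal N-W(z,z_0')|\le3$.

Under $\mathbb E_i$, the point $z_0'$ lies within $2\varepsilon$ of a point with law $\nu_i$. For small $\varepsilon$, uniform continuity of $W$ gives
$$|\Lambda_s-\tau a|\le7\tau\quad\text{on }\Sigma.\tag{8}$$

**Step 5: conclusion.** For small $\varepsilon$,
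$$\int a\,\rho_0^s\ \ge\ \int a\,d\mu-4\tau\|a\|_\infty-1\ \ge\ \int a\,d\mu-5 .$$
Proposition 2 and (8) give a periodic orbit $O_\varepsilon$ of some $G_s$, of period at most $d$, with
$$\langle a\rangle_{O_\varepsilon}\ge\int a\,d\mu-20 .$$
Let $\varepsilon\to0$. By (7), a subsequence of these orbits converges to a periodic orbit $O$ of $F$, possibly multiply covered, which satisfies the same inequality.

If $O$ lies outside $\mathbb D$, then $\langle a\rangle_O\le7$. Otherwise $O$ is an orbit of $f^n$, contained in an orbit $O'$ of $f$. Write $Q^{(n)}$ for the linking form of $f^n$. The proof of Lemma 1(a), applied to $f^n$, and Lemma 6(ii) give $\langle a\rangle_O\le Q^{(n)}(\delta_O,\nu)+7$. The form $Q^{(n)}$ is invariant under $f_*$, because $w_N\circ(f\times f)-w_N$ is bounded independently of $N$. Since $f_*\nu=\nu$, averaging gives $Q^{(n)}(\delta_O,\nu)=nQ(\delta_{O'},\nu)$.

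In both cases, (6) yields
$$nQ(\mu,\nu)\le n\max\Big\{0,\ \sup_{O'\in\mathcal P}Q(\delta_{O'},\nu)\Big\}+34 .$$
Divide by $n$ and let $n\to\infty$. ∎

**Corollary 7.** *For every finite signed invariant measure $\nu$ and every $\varepsilon>0$, there are a signed invariant measure $\sigma$ with finite support in $\operatorname{int}\mathbb D$ and a constant $c$ such that*
$$|Q(\cdot,\nu)-Q(\cdot,\sigma)-c|\le\varepsilon\quad\text{on }\mathcal M .$$

*Proof.* By linearity we may assume $\nu\in\mathcal M$. Let $\mathcal K$ be the closed convex hull of $\beta$ and the $\delta_O$.

Given $\mu_1,\dots,\mu_r\in\mathcal M$, the vector $(Q(\nu,\mu_i))_i$ lies in the compact convex set $\{(Q(\sigma',\mu_i))_i:\sigma'\in\mathcal K\}$. Otherwise a separating linear functional would contradict Proposition 5. By compactness of $\mathcal K$, some $\sigma'\in\mathcal K$ satisfies $Q(\sigma',\cdot)=Q(\nu,\cdot)$ on all of $\mathcal M$.

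Approximate $\sigma'$ by a finite convex combination of $\beta$ and periodic measures. Since $Q$ is continuous on the compact space $\mathcal M\times\mathcal M$, this approximates $Q(\sigma',\cdot)$ uniformly. By Lemma 1(b), the terms supported on $\partial\mathbb D$ contribute a constant. ∎

## 5. Linking with a finite set

**Proposition 8.** *Let $\sigma$ be a signed invariant measure with finite support in $\operatorname{int}\mathbb D$, and let $O_0\in\mathcal P$. The closure of $\{Q(\delta_O,\sigma):O\in\mathcal P\}$ contains the closed interval between $Q(\beta,\sigma)$ and $Q(\delta_{O_0},\sigma)$.*

If $O_0\subset\partial\mathbb D$, this follows from Lemma 1(b). Otherwise put $P=O_0\cup\operatorname{supp}\sigma$. Replace each point of $P$ by its circle of directions, obtaining a compact surface $\Omega$. Since $f$ is $C^1$, it induces a homeomorphism of $\Omega$, still denoted $f$. Let $\tilde\Omega$ be the universal cover, $\Gamma$ its deck group, and $\tilde f$ a lift.

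### 5.1. Classical tools

We use the topological Poincaré–Birkhoff theorem, which goes back to Kerékjártó; see [Gu] and [LC1].

**(PB)** Let $\hat h$ be a homeomorphism of the closed annulus, isotopic to the identity. Let $\gamma$ generate the deck group, and let a lift $\tilde h$ have translation numbers $r_-$ and $r_+$ on the two boundary lines. If $p/q$ lies strictly between them, then either $\gamma^{-p}\tilde h^q$ has a fixed point, or some essential simple closed curve is disjoint from its image under $\hat h^q$.

When $|P|\ge2$, we also use the following facts from Nielsen–Thurston theory. See [T, FLP, CB] for (T1)–(T3), and [JG, Bo] for (T4).

**(T1)** Some power $h=f^N$ is isotopic relative to $\partial\Omega$ to a homeomorphism $\phi$ of the following form. The surface is divided into finitely many pieces of negative Euler characteristic, separated from each other and from $\partial\Omega$ by essential annuli. The map $\phi$ preserves every piece, every annulus and each of their boundary circles. On each piece it is either the identity or a pseudo-Anosov map blown up at its marked points. In the latter case it preserves each singular half-leaf issuing from the boundary.

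Write $\tilde h=\tilde f^N$, and let $\tilde\phi$ be the lift obtained from $\tilde h$ through this isotopy.

**(T2)** Adding its boundary at infinity turns $\tilde\Omega$ into a closed disk. Lifted homeomorphisms extend to this disk, and $\tilde h=\tilde\phi$ at infinity. For $\gamma\ne1$ in $\Gamma$, removing the two fixed points of $\gamma$ and dividing by $\langle\gamma\rangle$ gives a closed annulus. A lifted singular half-leaf issuing from a boundary line of a pseudo-Anosov piece converges to a point at infinity other than the endpoints of that line.

**(T3)** A pseudo-Anosov map has a Markov partition whose singular and marked points lie on rectangle boundaries. Its transition graph is strongly connected, and the coding is finite-to-one. Only finitely many periodic orbits meet the rectangle boundaries.

**(T4)** Suppose that $\tilde\phi^q(\tilde z)=\gamma\tilde z$, where $\tilde z$ lies over a nonsingular interior point of a pseudo-Anosov piece. Then $\tilde h^q(\tilde y)=\gamma\tilde y$ for some $\tilde y\in\tilde\Omega$. (The point is alone in its Nielsen class and has index $\pm1$, so the class persists under isotopy.)

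### 5.2. Annular covers have no free essential curve

**Lemma 9.** *Let $\Pi:\mathbb A\to\operatorname{int}\mathbb D\setminus P$ be a covering by an open annulus. Let $\hat g$ be a homeomorphism of $\mathbb A$ that preserves each end and lifts a positive power $g$ of $f$. Then every essential simple closed curve in $\mathbb A$ meets its image under $\hat g$.*

*Proof.* Otherwise some smooth compact essential annulus $B\subset\mathbb A$ is disjoint from $\hat g(B)$. Choose a smooth function $\ell:\mathbb A\to[0,1]$ equal to $0$ on one side of $B$ and to $1$ on the other. The function $\ell\circ\hat g-\ell$ has compact support and constant sign, and it is nonzero wherever $0<\ell<1$. Replacing $\ell$ by $1-\ell$ if necessary, assume it is nonnegative.

Let $\Pi_*$ denote summation over the fibers. The form $\Pi_*d\ell$ is smooth, closed and compactly supported. Extend it by zero to $\mathbb D$ and write it as $dL$, with $L=0$ on $\partial\mathbb D$. Then
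$$L\circ g-L=\Pi_*(\ell\circ\hat g-\ell),$$
because both sides have the same differential and vanish on $\partial\mathbb D$.

Thus $L$ is nonconstant, $L\circ g\ge L$, and $L\circ g>L$ wherever $dL\neq0$. By Sard's theorem, $L$ has a regular value $c$ with $\min L<c<\max L$. The map $g$ sends the compact set $\{L\ge c\}$ into $\{L>c\}$. For small $\varepsilon$, no $\varepsilon$-chain can leave this set. This contradicts the chain transitivity of $g$. ∎

### 5.3. Proof of Proposition 8

On $\tilde\Omega$, choose a continuous branch of
$$u=\frac1{2\pi}\sum_{x\in P}\sigma(\{x\})\arg(z-x).$$
Then $u\circ\gamma=u+\chi(\gamma)$ for a homomorphism $\chi:\Gamma\to\mathbb R$.

Over $\mathbb D\setminus P$, consider the function $u\circ\tilde f-u-\int w_1(\cdot,x)\,d\sigma(x)$. It is continuous. Since $\sigma$ is invariant, it takes values in the countable set $\sum_x\sigma(\{x\})\mathbb Z$. So it is a constant $c_0$, and $u\circ\tilde f-u$ descends to $\Omega$. Summing along orbits and using continuity gives
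$$\Big|u\circ\tilde f^n-u-nc_0-\int W_n(\cdot,x)\,d\sigma(x)\Big|\le\|\sigma\|\quad\text{on }\Omega,\tag{9}$$
where $\|\sigma\|$ is the total variation.

If $|P|\ge2$, take $h$ and $\phi$ from (T1). If $|P|=1$, take $N=1$ and $\phi=h=f$, and regard $\Omega$ as a single annulus with no pieces. The lifts $\tilde h$ and $\tilde\phi$ induce the same automorphism of $\Gamma$. Hence
$$\psi_h=u\circ\tilde h-u,\qquad\psi_\phi=u\circ\tilde\phi-u$$
both descend to $\Omega$. They agree on $\partial\Omega$.

Let $\mathcal V$ be the closure of the set of averages of $\psi_h$ over periodic orbits of $h$ in $\Omega$. By (9) and Lemma 1(a):

- each such average equals $N(Q(\delta_O,\sigma)+c_0)$, where $O\in\mathcal P$ is the corresponding orbit of $f$ in $\mathbb D$;
- the average for an invariant measure on $\partial\mathbb D$ is $N(Q(\beta,\sigma)+c_0)$;
- the average for an invariant measure on a circle over a point of $O_0$ is $N(Q(\delta_{O_0},\sigma)+c_0)$.

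We must show that $\mathcal V$ contains the interval between the last two numbers.

On each boundary circle of the decomposition, all invariant measures give $\psi_\phi$ the same average, since it is determined by a translation number. Call this average the *value* of the circle.

**Claim.** *For each piece and each annulus, there is a compact interval that contains the values of its boundary circles and is either a point or a subset of $\mathcal V$.*

*Identity pieces.* On a lift of the piece, $\tilde\phi$ agrees with a deck transformation. So $\psi_\phi$ is constant on the piece.

*Pseudo-Anosov pieces.* Choose a lift $\tilde R$ of each open Markov rectangle $R$. For $z\in R$, put $v(z)=u(\tilde z)$, where $\tilde z\in\tilde R$ lies over $z$. The function $v$ is bounded.

An edge $e:R\to R'$ of the transition graph corresponds to a part of $\tilde\phi(\tilde R)$ lying in some translate $\gamma_e\tilde R'$. Give it the weight $\chi(\gamma_e)$. For a point $z$ following this edge,
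$$\psi_\phi(z)=\chi(\gamma_e)+v(\phi z)-v(z).$$

Let $J$ be the interval spanned by the mean weights of the finitely many simple closed paths in the graph. The weight of any path of length $n$ is within a constant of $nJ$. The same therefore holds for the $n$-th Birkhoff sum of $\psi_\phi$ on a dense subset of the piece, and by continuity on the whole piece. So $J$ contains the boundary values.

Suppose that $J$ is not a point. The graph is strongly connected, so concatenating closed paths gives mean weights dense in $J$. By (T3), all but finitely many of these numbers are averages over periodic orbits that stay in the open rectangles. If $\tilde\phi^q\tilde z=\gamma\tilde z$ for such an orbit, its average is $\chi(\gamma)/q$. By (T4), $\psi_h$ has the same average over a periodic orbit of $h$. Hence $J\subset\mathcal V$.

*Annuli.* Choose a strip lifting the annulus, with stabilizer $\langle\gamma\rangle$. Choose $\eta\in\Gamma$ such that $\tilde\phi'=\eta^{-1}\tilde\phi$ preserves the strip. Both $\tilde\phi'$ and $\tilde h'=\eta^{-1}\tilde h$ commute with $\gamma$. Let $r_\pm$ be the translation numbers of $\tilde\phi'$ on the two sides of the strip. The boundary values are
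$$\chi(\eta)+r_\pm\chi(\gamma).$$

By (T2), $\tilde h'$ induces a homeomorphism of the closed annulus that compactifies $\tilde\Omega/\langle\gamma\rangle$. When $|P|=1$, this annulus is $\Omega$ itself. We check that the boundary translation numbers of $\tilde h'$ are again $r_\pm$.

This is immediate for a side lying over $\partial\Omega$. For a side adjacent to a piece, the corresponding number $r$ is an integer. The map $\gamma^{-r}\tilde\phi'$ either fixes the adjacent lifted piece pointwise or preserves a singular half-leaf issuing from that side. In both cases it fixes a point at infinity on that side, distinct from the fixed points of $\gamma$. By (T2), so does $\gamma^{-r}\tilde h'$. This proves the assertion.

A curve disjoint from its image can be pushed slightly into the open annulus and remains disjoint from its image. So Lemma 9 excludes the second alternative in (PB). For each rational $p/q$ strictly between $r_-$ and $r_+$, we obtain a point with $(\tilde h')^q\tilde y=\gamma^p\tilde y$. It lies in the interior, because $p/q\ne r_\pm$. It projects to a periodic point of $h$ whose $\psi_h$-average is
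$$\chi(\eta)+\frac pq\chi(\gamma).$$
So the interval between the two boundary values is a point or lies in $\mathcal V$. This proves the Claim.

Adjacent regions have intersecting intervals, and $\Omega$ is connected. Hence the union of these finitely many intervals is an interval. It contains the values of all components of $\partial\Omega$. If it is a point, then $Q(\beta,\sigma)=Q(\delta_{O_0},\sigma)$ and there is nothing to prove. Otherwise all but finitely many of its points lie in the closed set $\mathcal V$, so all of them do. ∎

## 6. Proofs of the main results

**Proof of Theorem A.** (1) Let $Z$ be the closure of $\{Q(\delta_O,\nu):O\in\mathcal P\}$. It is compact, and it is nonempty by Brouwer's fixed point theorem.

Fix $O_0\in\mathcal P$ and $\varepsilon>0$, and take $\sigma$ from Corollary 7. By Proposition 8, every number between $Q(\beta,\nu)$ and $Q(\delta_{O_0},\nu)$ is within $2\varepsilon$ of $Z$. Since $\varepsilon$ and $O_0$ are arbitrary, $Z$ is an interval containing $Q(\beta,\nu)$.

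Proposition 5, applied to $\nu$ and $-\nu$, now gives $Q(\mu,\nu)\in Z$ for every $\mu\in\mathcal M$. The reverse inclusion holds because $\mathcal M$ is compact and $Q$ is continuous.

(2) By (1), $Q(\mu,\nu)\le\sup_OQ(\delta_O,\nu)$ for every signed invariant $\nu$. Repeat the separation and compactness argument of Corollary 7, omitting $\beta$ from the convex hull. ∎

**Proof of Corollary C.** Take $\nu=\omega$ in Theorem A(1) and use Lemma 1(c). The numbers $\mathrm{CAL}$ and $\theta$ correspond to $\mu=\omega$ and $\mu=\beta$. Every limit point of Birkhoff averages of $A$ is the integral of $A$ against an invariant measure. ∎

**Proof of Corollary B.** If there is only one periodic point, Theorem A(1) shows that $Q(\cdot,\nu)$ is constant on $\mathcal M$. For $\nu\in\mathcal M$, this constant is $Q(\beta,\nu)=\theta$.

Fix $n$. For $z,z'$ on distinct orbits, replacing $w_1$ by $w_n/n$ changes the double average by $O(n/N)$, uniformly in $z$ and $z'$. Replacing $w_n/n$ by $W_n/n$ changes it by at most $1/n$. Along any sequence of pairs with $N\to\infty$, the two empirical measures subconverge to members of $\mathcal M$. By Lemma 1(a), every limit point of the double averages is within $\frac5{2n}$ of $\theta$. Since $n$ is arbitrary, the averages converge uniformly to $\theta$.

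For a pseudo-rotation, Lemma 1(c) gives $\int A\,d\mu=\theta$ for all $\mu\in\mathcal M$. This implies both $\mathrm{CAL}=\theta$ and the uniform convergence of the Birkhoff averages of $A$. ∎

**Proof of Corollary D.** Apply Theorem A(1) in each variable in turn. The last assertion follows because $Q$ attains its minimum on $\mathcal M\times\mathcal M$. ∎
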